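\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{defini}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Max}{\mathsf{Max}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\oh}{\hat\omega}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\norm}[1]{\|#1\|}

\title{\sc On the Optimal Resolvent Growth and Local Energy Decay for Anisotropic Maxwell Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Burq's exponential resolvent bound fails for Maxwell's equations, and we find the exponent that replaces it. For every anisotropic Lipschitz medium in $\R^3$ that equals the vacuum outside a ball, the cut-off resolvent at high frequency $\om$ is bounded by $\exp(c\,\om^2\log\om)$, whatever the trapping. There is a $C^\infty$ medium for which it exceeds $\exp(\om^2/\log^2\om)$ along a sequence of frequencies. As an application, the optimal universal rate of local energy decay is $(\log t)^{-1/2+o(1)}$, in contrast to $(\log t)^{-1}$ for scalar waves.\\[1ex]
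{\bf AMS MSC-Classifications} 35Q60, 35P25, 35B60, 78A45
\end{abstract}

\tableofcontents

\section{Introduction}

Once a radiation problem is known to be uniquely solvable, one asks how large its solution operator can become at high frequencies. For scalar waves Burq \cite{burq} gave an answer that needs no assumption on the rays. For any smooth, compactly supported perturbation of the Laplacian, isotropic or not, the cut-off resolvent is bounded by $e^{c\om}$, and solutions whose data have one extra derivative decay locally like $(\log t)^{-1}$. Exponential growth does occur \cite{ralston}. The theorem has been extended, for instance, to transmission problems \cite{bella} and to Lipschitz wave speeds \cite{shapiro}.

Less is known for Maxwell's equations. The solution theory at a fixed frequency is due to Picard, Weck and Witsch \cite{pww}; see also Pauly \cite{pauly}. Eller and Yamamoto \cite{ey} proved a Carleman estimate for the time-harmonic system with anisotropic $C^1$-coefficients. Resolvent bounds that are explicit in the frequency were obtained by Chaumont-Frelet, Moiola and Spence \cite{cms} under monotonicity conditions which exclude trapping; see also \cite{nontrap} for nontrapping exterior problems. To the best of our knowledge, it has remained open whether Burq's theorem holds in general anisotropic media, and no substitute for it was known.

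We consider
\begin{equation}\label{max}
-\curl H+i\om\eps E=-i\eps F,\qquad \curl E+i\om\mu H=-i\mu G\qquad\text{in }\R^3
\end{equation}
with the outgoing radiation condition. The matrices $\eps,\mu$ are real, symmetric and positive definite. With the notation of \cite{pauly},
$$u:=(E,H),\quad f:=(F,G),\quad M:=\begin{bmatrix}0&-\curl\\ \curl&0\end{bmatrix},\quad \Lambda:=\begin{bmatrix}\eps&0\\0&\mu\end{bmatrix}$$
and $M_\Lambda:=i\Lambda^{-1}M$, the system \eqref{max} reads $(M_\Lambda-\om)u=f$. We settle the question in three steps:
\begin{description}
\item[\quad step 1:] in every Lipschitz medium the cut-off resolvent is at most $\exp(c\,\om^2\log\om)$ (Theorem \ref{upper});
\item[\quad step 2:] for every function $h(\om)\to0$ there is a $C^\infty$ medium in which it reaches $\exp(h(\om)\om^2/\log\om)$ along a sequence (Theorem \ref{lower});
\item[\quad step 3:] the optimal exponent in the logarithmic decay of local energy is $1/2$ (Theorem \ref{decay}).
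\end{description}

The tool for step 1 is the key idea of \cite{pww} and \cite[Lemma 3.1]{pauly}: a weighted Hodge--Helmholtz decomposition in the whole space carries estimates for scalar second order equations over to Maxwell's equations. There the weights are polynomial and the frequency stays in a compact set. We use exponential weights $e^{\tau\varphi}$ instead and make the decomposition uniform in $\tau$. For $f=0$ this gives, up to cut-off terms,
$$\tau^{1/2}\norm{e^{\tau\varphi}u}\le c\,\norm{e^{\tau\varphi}Mu}\le c\,\om\norm{e^{\tau\varphi}u},$$
which is useful only for $\tau\ge c\,\om^2$. For scalar waves $\tau\ge c\,\om$ suffices.

Step 2 shows that this loss is real. A biaxial crystal carries two evanescent waves with a given tangential wave vector, and their decay rates can meet at a square root branch point. Such points bound the region of Narimanov's `ghost waves' \cite{nari}. We let the axes of the crystal rotate with the depth. Heuristically, a wave with tangential wave number $K$ then increases its decay rate by $(\om K\rho)^{1/2}$ within a distance $\rho$ from the branch point. As soon as $\rho\gg(\om K)^{-1/3}$, a tiny perturbation of $\eps$ converts it into a wave with larger $K$, which starts at its own branch point. So $K$ grows with the depth according to $K'\approx(\om K)^{2/3}$ and comes close to $\om^2$. Gluing waves of increasing frequency is the classical technique of Pli\'s \cite{plis} and Cohen, see \cite[Section 13.6]{horm}, and of Meshkov \cite{mesh}. Counterexamples to unique continuation for Maxwell's equations with H\"older coefficients are due to Demchenko \cite{dem}. Our medium, however, is smooth and has the unique continuation property.

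\section{Definitions and preliminaries}

Let $r:=|x|$ and $\xi:=x/r$. We write $B_R(x_0)$ for open balls, $B_R:=B_R(0)$ and $S_R:=\partial B_R$. The norm of $L^2(U)$ is $\norm{\cdot}_U$, and we omit $U$ if it is the whole space. On pairs of fields, $\dv$ acts on each member. The letter $c$ denotes positive constants which do not depend on the frequency or on the fields. To treat high and low frequencies together we put
$$\oh:=|\om|+1/|\om|\ge2,\qquad\om\in\R\setminus\{0\}.$$

\begin{defini}
We call $\Lambda$ {\sf admissible} if $\eps$ and $\mu$ are real, symmetric, uniformly positive definite and Lipschitz continuous on $\R^3$, and equal to the identity outside some ball $B_{r_0}$.
\end{defini}

Throughout, $\Lambda$ is admissible and $R>\max\{r_0,1\}$ is arbitrary but fixed. The operator $\cM:=M_\Lambda$ with domain $H(\curl)^2$ is self-adjoint with respect to $\langle\Lambda\,\cdot\,,\cdot\,\rangle$. The associated norm is $\norm{\cdot}_\Lambda$.

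\begin{defini}
Let $\om\in\R\setminus\{0\}$ and let $f\in L^2$ have compact support. We say that $u\in H_{\rm loc}(\curl)^2$ solves $\Max(\Lambda,\om,f)$ if $(M_\Lambda-\om)u=f$ and $(\partial_r-i\om)u=o(1/r)$ uniformly in $\xi$.
\end{defini}

Near infinity the Cartesian components of $u$ solve Helmholtz' equation. The radiation condition is equivalent to the Silver--M\"uller condition
\begin{equation}\label{sm}
(S+1)u=o(1/r),\qquad Su:=(-\xi\times H,\ \xi\times E);
\end{equation}
see \cite[Section 6.2]{ck}. Compactly supported fields satisfy it trivially.

In Section 6 we need the following case of the limiting absorption principle \cite[Theorems 6.9 and 6.15]{pauly}. Here $L^2_s:=(1+r^2)^{-s/2}L^2$.

\begin{theo}\label{lap}
Suppose that $\cM$ has no eigenvalue in $\R\setminus\{0\}$, and let $s>1/2$. Then $(\cM-z)^{-1}:L^2_s\to L^2_{-s}$ extends continuously from $\operatorname{Im}z>0$ to $\{\operatorname{Im}z\ge0\}\setminus\{0\}$.
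\end{theo}

\section{A decomposition lemma}

For a real weight function $\varphi$ and $\tau>0$ we write $\norm{v}_\tau:=\norm{e^{\tau\varphi}v}$.

\begin{lem}\label{deco}
Let $\varphi\in C^\infty(\R^3)$ have bounded first and second derivatives and $\inf|\nabla\varphi|>0$. There are $c,\tau_0>0$ such that for $\tau\ge\tau_0$ every compactly supported $E\in H(\curl)$ with $\dv\eps E\in L^2$ can be written as
$$E=\nabla p+Z,\qquad p\in H^2_{\rm loc},\quad Z\in H^1_{\rm loc},$$
where
\begin{itemize}
\item[\bf(i)] $\norm{\nabla p}_\tau+\tau\norm{p}_\tau\le c\norm{E}_\tau$;
\item[\bf(ii)] $\norm{\nabla Z}_\tau+\tau\norm{Z}_\tau\le c\norm{\curl E}_\tau$;
\item[\bf(iii)] $\norm{\dv\eps\nabla p}_\tau\le c\big(\norm{\curl E}_\tau+\norm{\dv\eps E}_\tau\big)$.
\end{itemize}
\end{lem}

\begin{proof}
We may assume that $E$ is real. We work with the conjugated derivatives, as in Witten's complex \cite{witten}. Put $b:=\tau\nabla\varphi$. For $q\in H^1$ and large $\tau$,
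\begin{equation}\label{coerc}
\norm{\nabla q-bq}^2=\norm{\nabla q}^2+\int(|b|^2+\dv b)q^2\ge\norm{\nabla q}^2+c\tau^2\norm{q}^2.
\end{equation}
Hence $(\nabla-b)H^1$ is closed in $L^2$, and orthogonal projection gives
$$e^{\tau\varphi}E=(\nabla-b)q+z,\qquad\dv z+b\cdot z=0.$$
Set $p:=e^{-\tau\varphi}q$ and $Z:=e^{-\tau\varphi}z$. Then $E=\nabla p+Z$, and (i) follows from \eqref{coerc}.

Moreover, $\curl z-b\times z=e^{\tau\varphi}\curl E$. Thus $\curl z$ and $\dv z$ belong to $L^2$, so $z\in H^1$ and $\norm{\nabla z}^2=\norm{\curl z}^2+\norm{\dv z}^2$. Using
$$(b\cdot z)\dv z-(b\times z)\cdot\curl z=b\cdot\dv\big(z\otimes z-\tfrac12|z|^2\big)$$
and integrating by parts, we find
\begin{align*}
\norm{\curl E}_\tau^2&=\norm{\curl z-b\times z}^2+\norm{\dv z+b\cdot z}^2\\
&\ge\norm{\nabla z}^2+\norm{\,|b|z}^2-c\tau\norm{z}^2.
\end{align*}
This proves (ii). Finally, $\dv\eps\nabla p=\dv\eps E-\dv\eps Z$. Since $\eps$ is Lipschitz, (iii) follows from (ii), and $p\in H^2_{\rm loc}$ by interior regularity.
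\end{proof}

We now transfer the scalar Carleman estimate, Lemma \ref{scalar}, to vector fields. For $C^1$-coefficients an estimate of this kind was obtained by Calder\'on's method in \cite{ey}.

\begin{lem}\label{carl}
Let $U$ be open and bounded, and let $\psi$ be smooth near $\overline U$ with $\nabla\psi\ne0$ on $\overline U$. Let $\varphi:=e^{\gamma\psi}$ with $\gamma$ large, and let $U'\subset U$ be compact. There are $c,\tau_0>0$ such that
$$\tau^{1/2}\norm{u}_\tau\le c\big(\norm{Mu}_\tau+\norm{\dv\Lambda u}_\tau\big)$$
for all $\tau\ge\tau_0$ and all $u\in H(\curl)^2$ with $\dv\Lambda u\in L^2$ and $\supp u\subset U'$.
\end{lem}

\begin{proof}
It suffices to treat $E$. A finite partition of unity produces errors $c\norm{E}_\tau$, which can be absorbed. So we may assume $\supp E\subset B_\delta(x_0)$ with small $\delta$ and $B_{3\delta}(x_0)\subset U$. Outside $B_{2\delta}(x_0)$ we interpolate between $\varphi$ and its affine Taylor polynomial at $x_0$. The gradient of the new weight is $\nabla\varphi(x_0)+O(\delta)$ on $\R^3$, so Lemma \ref{deco} applies.

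Let $\chi\in C_c^\infty(B_{2\delta}(x_0))$ equal $1$ on $B_\delta(x_0)$. On this ball $E=\nabla(\chi p)+Z$. Lemmas \ref{scalar} and \ref{deco} give
\begin{align*}
\tau^{1/2}\norm{E}_\tau&\le c\big(\norm{\dv\eps\nabla p}_\tau+\norm{\nabla p}_\tau+\norm{p}_\tau\big)+\tau^{1/2}\norm{Z}_\tau\\
&\le c\big(\norm{\curl E}_\tau+\norm{\dv\eps E}_\tau+\norm{E}_\tau\big).
\end{align*}
For large $\tau$ the last term is absorbed.
\end{proof}

\section{An upper bound}

In this section $u$ solves $\Max(\Lambda,\om,f)$ with $\supp f\subset\overline{B_R}$. By complex conjugation we may assume $\om>0$. We put $\Sigma:=B_{5R}\setminus B_{4R}$. As in \cite{burq}, we combine an interior estimate with an exterior one.

\begin{lem}\label{inner}
$\norm{u}_{B_{2R}}\le e^{c\oh^2}\big(\norm{f}+\norm{u}_\Sigma\big)$.
\end{lem}

\begin{proof}
In $B_{5R}$ we split $f=f_0+f_1$, where $f_0$ is the $\Lambda$-orthogonal projection of $f$ onto $(\nabla H^1_0(B_{5R}))^2$. Then $Mf_0=0$ and $\dv\Lambda f_1=0$. So $v:=u+f_0/\om$ satisfies
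$$(M+i\om\Lambda)v=-i\Lambda f_1,\qquad\dv\Lambda v=0\qquad\text{in }B_{5R}.$$
Let $x_\pm:=(\pm R,0,0)$. Choose $\chi\in C_c^\infty(B_{5R})$ which vanishes on $B_{R/4}(x_\pm)$ and equals $1$ on $B_{4R}\setminus B_{R/2}(x_\pm)$. Lemma \ref{carl} with $\psi=|x-x_\pm|$ yields
$$\tau^{1/2}\norm{\chi v}_\tau\le c\big(\om\norm{\chi v}_\tau+\norm{\chi f_1}_\tau+\norm{\,|\nabla\chi|v}_\tau\big).$$
We take $\tau:=c_1\oh^2$ with a large constant $c_1$ and absorb the first term on the right. We have $\varphi\ge e^{\gamma R}$ outside $B_R(x_\pm)$ and $\varphi\le e^{\gamma R/2}$ in $B_{R/2}(x_\pm)$. Therefore
$$\norm{v}_{B_{4R}\setminus B_R(x_\pm)}\le e^{c\tau}\big(\norm{f}+\norm{v}_\Sigma\big)+c\,e^{-\tau/c}\norm{v}_{B_{4R}}.$$
The two sets on the left cover $B_{4R}$. We add the two estimates and absorb the last terms, enlarging $c_1$ if necessary. Since $\norm{u-v}_{B_{5R}}\le c\,\oh\norm{f}$, the lemma follows.
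\end{proof}

\begin{lem}\label{outer}
For every integer $N\ge8R\oh$,
$$\norm{u}_\Sigma^2\le c(N+1)^{4N+1}\norm{f}\,\norm{u}_{B_R}+(N+1)2^{-N}\norm{u}_{B_{2R}}^2.$$
\end{lem}

\begin{proof}
For $r>R$ we expand the components of $u$ in spherical harmonics and outgoing spherical Hankel functions $h_\ell$. This gives numbers $a_\ell\ge0$ with
$$\Psi(r):=\norm{u}_{S_r}^2=\sum_{\ell\ge0}a_\ell\,m_\ell(\om r),\qquad m_\ell(t):=t^2|h_\ell(t)|^2.$$
By \cite[\S10.49(iv)]{dlmf},
$$m_\ell(t)=\sum_{j=0}^\ell\frac{s_{\ell,j}}{t^{2j}},\qquad s_{\ell,0}=1,\qquad\frac{s_{\ell,j+1}}{s_{\ell,j}}=\frac{2j+1}{2j+2}(\ell+j+1)(\ell-j).$$
In particular, $\Psi$ is nonincreasing and $\Psi(\infty)=\sum a_\ell$.

Let $t:=4R\om$. For $\ell\le N$ the quotients of consecutive terms of $m_\ell(t)$ are at most $(N+1)^4$, so $m_\ell(t)\le(N+1)^{4N+1}$. For $\ell>N$ and $j\le\ell/2$ they are at least $\ell^2/(4t^2)\ge1$, so
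$$m_\ell(t)\le(\ell+1)\sum_{j\ge\ell/2}s_{\ell,j}t^{-2j}\le(\ell+1)2^{-\ell}m_\ell(t/2).$$
Consequently,
$$\Psi(4R)\le(N+1)^{4N+1}\Psi(\infty)+(N+1)2^{-N}\Psi(2R).$$
By Gauss' theorem and the symmetry of $\Lambda$,
$$\langle Su,u\rangle_{S_r}=2\operatorname{Re}\langle Mu,u\rangle_{B_r}=2\operatorname{Re}\langle-i\Lambda f,u\rangle.$$
By \eqref{sm} the left side tends to $-\Psi(\infty)$. Thus $\Psi(\infty)\le c\norm{f}\norm{u}_{B_R}$. It remains to note that $\norm{u}_\Sigma^2\le R\Psi(4R)$ and $R\Psi(2R)\le\norm{u}_{B_{2R}}^2$.
\end{proof}

\begin{theo}\label{upper}
Let $\Lambda$ be admissible. There is $c=c(\Lambda,R)$ such that for all $\om\in\R\setminus\{0\}$ and all $f\in L^2$ supported in $\overline{B_R}$, every solution $u$ of $\Max(\Lambda,\om,f)$ satisfies
$$\norm{u}_{B_{2R}}\le\exp(c\,\oh^2\log\oh)\,\norm{f}.$$
\end{theo}

\begin{proof}
By the two lemmas, $X:=\norm{u}_{B_{2R}}$ satisfies
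$$X^2\le e^{c\oh^2}\big(\norm{f}^2+(N+1)^{4N+1}\norm{f}X+(N+1)2^{-N}X^2\big).$$
For $N:=\lceil c_2\oh^2\rceil$ with large $c_2$, the coefficient of $X^2$ on the right is at most $1/2$. The assertion follows.
\end{proof}

\section{Super-exponential growth}

The exponent $2$ in Theorem \ref{upper} cannot be lowered:

\begin{theo}\label{lower}
Let $h$ be a positive function with $h(\om)\to0$ as $\om\to\infty$. There exist an admissible $\Lambda\in C^\infty$, frequencies $\om_n\to\infty$ and fields $u_n\in C_c^\infty(B_{r_0})$ with
$$\norm{u_n}=1,\qquad\norm{(M_\Lambda-\om_n)u_n}_{H^1}\le\exp\Big(-h(\om_n)\frac{\om_n^2}{\log\om_n}\Big).$$
\end{theo}

We first work on the flat manifold $\T^2\times\R$, where $\T:=\R/2\pi\mathbb Z$, with coordinates $(y,s)$ and $\mu=1$. If
\begin{equation}\label{cc}
\curl\curl E=\om^2\eps E,
\end{equation}
then $u=(E,i\om^{-1}\curl E)$ solves $(M+i\om\Lambda)u=0$.

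\subsection{Evanescent waves in a twisted crystal}

Let $b\in C_c^\infty(\R)$ with $0\le b\le1/2$, and put
$$\eps_b:=\diag\big(1+b(s)Q(s),\,1\big),\qquad Q(s):=\begin{bmatrix}\sin s&\cos s\\ \cos s&-\sin s\end{bmatrix}.$$
For $\om\ge1$ and $k=K(\cos\theta,\sin\theta)$ with $K\ge4\om$ and $\theta\in\R$ we define
$$\kappa:=\sqrt{K^2-\om^2},\qquad\alpha:=2\arcsin(\om/K),\qquad t:=\alpha-2\theta,\qquad\sigma:=s-t.$$
We call $t$ a {\sf turning point} of $k$. We only consider $0\le\sigma\le1/2$, where $\sigma+2\alpha<\pi/2$.

Suppose that $w=(w_1,w_2)$ is a real solution of
\begin{equation}\label{ode}
w''=\kappa^2w+\frac{bK^2}{2}\begin{bmatrix}\sin(\sigma+\alpha)&\sin(\sigma+2\alpha)\\ \sin\sigma&\sin(\sigma+\alpha)\end{bmatrix}w.
\end{equation}
Put $W:=w_1+w_2$ and $e:=\kappa W(\cos\theta,\sin\theta)+\om(w_2-w_1)(-\sin\theta,\cos\theta)$. Then
\begin{equation}\label{mode}
E:=\big(e\cos(k\cdot y),\ K\kappa^{-1}W'\sin(k\cdot y)\big)
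\end{equation}
solves \eqref{cc} with $\eps=\eps_b$; this is verified in Appendix B. Note that all entries in \eqref{ode} are nonnegative. Where $b$ equals a constant $a\in(0,1/2]$, the larger eigenvalue of the full coefficient matrix is $\lambda^2$, with
\begin{equation}\label{lam}
\lambda(K,\sigma):=\Big(\kappa^2+\frac{aK^2}{2}\sin(\sigma+\alpha)+\frac{aK^2}{2}\sqrt{\sin\sigma\,\sin(\sigma+2\alpha)}\Big)^{1/2}.
\end{equation}
Clearly $K/2\le\lambda\le2K$.

\begin{lem}\label{waves}
Let $k\in\mathbb Z^2$ with $K\ge4\om$ and turning point $t$. On $\T^2\times[t,t+1/2]$ there are a real solution $E$ of \eqref{cc} with $\eps=\eps_b$ and a positive function $A(s)$, its {\sf amplitude}, such that
\begin{itemize}
\item[\bf(i)] $A/2\le|E|\le3A$, and $|\nabla^nE|\le c_{n,b}K^nA$ for all $n$;
\item[\bf(ii)] $K/2\le-A'/A\le2K$;
\item[\bf(iii)] if $b=a$ on $[s',s'']\subset[t,t+1/2]$, then with an absolute constant $c$
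$$\Big|\log\frac{A(s')}{A(s'')}-\int_{s'}^{s''}\lambda(K,s-t)\,ds\Big|\le c\log K.$$
\end{itemize}
\end{lem}

\begin{proof}
We solve \eqref{ode} backwards from $w=(1,1)$, $w'=-K(1,1)$ at $\sigma=1/2$, and set $A:=KW$. As a function of $-s$, the vector $(w,-w')$ solves a linear system with nonnegative coefficients. Hence $w_i>0$ and $w_i'<0$ throughout. It follows that
$$\tfrac{15}{16}K^2\le W''/W\le\tfrac32K^2.$$
The function $q:=-W'/W$ satisfies $q'=q^2-W''/W$ and equals $K$ at the right end point. Since $q'>0$ at $q=2K$ and $q'<0$ at $q=K/2$, it cannot leave $[K/2,2K]$ as $s$ decreases. This is (ii).

We have $\kappa W\le|e|\le KW$, so (ii) and \eqref{mode} give the bounds for $|E|$. The signs imply $|w|+|w'|/K\le3W$. Differentiating \eqref{ode} gives $|w^{(n)}|\le c_{n,b}K^nW$, which completes (i).

For (iii) we may assume $s'\ge t+1/K$, because by (ii) the part $\sigma\le1/K$ contributes $O(1)$ to both terms. Let
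$$\nu:=\Big(\frac{\sin\sigma}{\sin(\sigma+2\alpha)}\Big)^{1/2},\qquad Y:=\nu(\lambda w_1-w_1')+(\lambda w_2-w_2').$$
By \eqref{ode}, $\nu w_1''+w_2''=\lambda^2(\nu w_1+w_2)$. Therefore
$$Y'=-\lambda Y+\nu'(\lambda w_1-w_1')+\lambda'(\nu w_1+w_2).$$
All four summands of $Y$ are positive, and $0\le\cot(\sigma+j\alpha)\le1/\sigma$ for $j=0,1,2$. Hence
$$|Y'/Y+\lambda|\le|\nu'/\nu|+|\lambda'/\lambda|\le c/\sigma.$$
We integrate this and use $\nu A\le Y\le4A$ and $\nu\ge cK^{-1/2}$.
\end{proof}

\begin{lem}\label{rates}
{\bf(i)} With absolute constants $c_1,c_2>0$, for $K\ge4\om$ and $0<\sigma\le1/2$,
$$\partial_\sigma\lambda\ge c_1a\sqrt{\om K/\sigma},\qquad|\partial_K\lambda|\le c_2.$$
{\bf(ii)} For $P\ge4\om$ and $\bar s\in\R$ there is $k\in\mathbb Z^2$ with $P\le K\le P+2$ which has a turning point in $[\bar s-6/P,\bar s]$.
\end{lem}

\begin{proof}
The three summands in \eqref{lam} are nondecreasing in $\sigma$. Differentiating only the factor $\sqrt{\sin\sigma}$ gives $2\lambda\,\partial_\sigma\lambda\ge c\,aK^2\sqrt{\alpha/\sigma}$. Since $\alpha\ge2\om/K$, the first estimate follows. Next,
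$$K|\partial_K\alpha|=2\om/\kappa\le\min\{2\alpha,1\}.$$
Thus $|K\partial_K\log\sin(\sigma+j\alpha)|\le2$ for $j=1,2$. So the logarithmic $K$-derivative of each summand is $O(1/K)$, and $|\partial_K\lambda|\le c\lambda/K$.

For (ii) take the vector in $\R^2$ with length $P+1$ and turning point $\bar s-3/P$. Move it along a segment of length less than $1$ to a lattice point. On this segment $|\nabla_kt|\le3/P$.
\end{proof}

\subsection{A guided wave and a confining layer}

Fix a smooth even function $V$ with $10^{-4}\le V\le1$, such that $V=10^{-4}$ for $|s|\le1/2$ and $V=1$ for $|s|\ge1$. Put $\eps^0:=\diag(1,1,1/V)$.

For large $m\in\mathbb N$ the bottom of the spectrum of $-\partial_s^2+m^2V$ in $L^2(\R)$ lies in $[10^{-4}m^2,10^{-4}m^2+\pi^2]$, hence below the essential spectrum. So it is an eigenvalue $\om^2$ with a positive, even, $L^2$-normalized eigenfunction $g$. Here $\om=\om(m)$ satisfies $m/\om\to100$. The field
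\begin{equation}\label{guided}
E_{-1}:=\big(g'\cos(my_1),\ 0,\ mVg\sin(my_1)\big)
\end{equation}
has $\curl E_{-1}=(0,-\om^2g\cos(my_1),0)$ and thus solves \eqref{cc} with $\eps=\eps^0$. For $s\ge1$ we call $A_{-1}:=mg$ its amplitude. There $g$ is an exponential function, Lemma \ref{waves}(i) holds with $K=m$, and
$$-A_{-1}'/A_{-1}=\sqrt{m^2-\om^2}\ge42\om.$$

The next lemma shows that an arbitrarily thin and weak layer confines this wave almost perfectly.

\begin{lem}\label{layer}
Let $I\subset(1,2)$ be a compact interval with $0<|I|\le1/4$, let $n\in\mathbb N$ and $0<d\le1/2$. There is $c_*>0$ such that the following holds for $\om=\om(m)$ and all large $m$. There are a smooth real symmetric matrix field $\hat\eps$ supported in $\{|s|\in I\}$ with $\norm{\hat\eps}_{C^n}\le d$, and a smooth $u$ supported in $\{|s|\le\max I\}$, such that with $\Lambda=\diag(\eps^0+\hat\eps,1)$
$$\norm{u}=1,\qquad\norm{u}_{H^1}\le e^{\om},\qquad\norm{(M+i\om\Lambda)u}_{H^1}\le\exp(-c_*\om^2/\log\om).$$
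\end{lem}

\begin{proof}
Write $I=[s_0,s_0+7\ell]$. Choose $b$ supported in $(s_0+\ell,s_0+7\ell)$ with $0\le b\le a$ and $b=a$ on $[s_0+2\ell,s_0+6\ell]$. We take $a\in(0,1/2]$ so small that $\norm{bQ}_{C^n}\le d/2$. Let
$$L:=C\log\om.$$
The constants $\delta\in(0,1]$ and $C\ge1$ will be fixed below, in this order and independently of $\om$. All statements are meant for sufficiently large $\om$. We construct the field for $s\ge0$ first.

\medskip\noindent{\it The wave numbers.}
Starting from $s_1:=s_0+2\ell$ and $P_1:=4\om$, we define for $j\ge1$
$$\Gamma_j:=(L\om P_j)^{1/3},\quad\rho_j:=L/\Gamma_j,\quad P_{j+1}:=P_j+\delta\Gamma_j,\quad s_{j+1}:=s_j+\rho_j.$$
Then $\om P_j\rho_j=\Gamma_j^2$, $\Gamma_j/P_j\le(L/\om)^{1/3}$ and $\rho_1=(L/2\om)^{2/3}$. Hence, uniformly in $j$,
\begin{equation}\label{unif}
P_{j+1}\le2P_j,\qquad\rho_j/2\le\rho_{j+1}\le\rho_j,\qquad6/P_j\le\rho_j/2,\qquad\delta\Gamma_j\ge2.
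\end{equation}
Since $\Gamma_jP_j^{-2/3}=(\om^2/L)^{1/3}\rho_j$, the mean value theorem gives
\begin{equation}\label{growth}
\frac\delta6\Big(\frac{\om^2}{L}\Big)^{1/3}\rho_j\le P_{j+1}^{1/3}-P_j^{1/3}\le\frac\delta3\Big(\frac{\om^2}{L}\Big)^{1/3}\rho_j.
\end{equation}
As $P_j\to\infty$, also $s_j\to\infty$. Let $N$ be the first index with $s_N\ge s_1+\ell$. Then $s_{N+1}\le s_0+4\ell$, and summation of \eqref{growth} yields
\begin{equation}\label{PN}
(\delta\ell/6)^3\,\om^2/L\le P_N\le\om^2-2.
\end{equation}

Put $P_0:=20\om$. For $0\le j\le N$, Lemma \ref{rates}(ii) provides $k_j\in\mathbb Z^2$ with length $K_j\in[P_j,P_j+2]$ and turning point $t_j\in[s_j-6/P_j,s_j]$. Let $E_j$ and $A_j$ be the corresponding wave and amplitude from Lemma \ref{waves}. They are defined at least for $s_j\le s\le s_0+7\ell$.

\medskip\noindent{\it Comparison of neighbouring waves.}
We will pass from $E_{j-1}$ to $E_j$ on the interval $J_j$, where
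$$J_0:=[s_0,s_0+\ell],\qquad J_j:=[s_j,s_{j+1}]\quad(1\le j\le N).$$
We multiply $E_0,E_1,\dots$ and their amplitudes successively by positive constants, so that $D_j:=\log(A_j/A_{j-1})$ vanishes at the midpoint $\bar s_j$ of $J_j$. We claim that, with an absolute constant $c_3$,
\begin{equation}\label{comp}
\operatorname{sgn}(s-\bar s_j)\,D_j(s)\ge\frac{\delta L}{2}\,\frac{|s-\bar s_j|}{|J_j|}-c_3\log\om,\qquad s\in J_j.
\end{equation}

By Lemma \ref{waves}(ii), $10\om\le-A_0'/A_0\le41\om$ and $-A_1'/A_1\le9\om$. So for $j=0,1$ we have $D_j'\ge\om\ge L/|J_j|$, and \eqref{comp} holds.

Let $j\ge2$ and $s\in J_j$. By \eqref{unif},
$$0\le s-t_j\le s-t_{j-1}\le3\rho_{j-1},\qquad t_j-t_{j-1}\ge\rho_{j-1}/2,$$
and $|K_j-K_{j-1}|\le2\delta\Gamma_{j-1}$. Lemma \ref{rates}(i) therefore gives
\begin{align*}
\lambda(K_{j-1},s-t_{j-1})-\lambda(K_j,s-t_j)&\ge\frac{c_1a}{4}\sqrt{\om P_{j-1}\rho_{j-1}}-2c_2\delta\Gamma_{j-1}\\
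&=\Big(\frac{c_1a}{4}-2c_2\delta\Big)\Gamma_{j-1}.
\end{align*}
We fix $\delta$ so small that the last bracket is at least $\delta$. Since $\Gamma_{j-1}\ge L/(2|J_j|)$ and $K_j\le\om^2$, Lemma \ref{waves}(iii) proves \eqref{comp}.

Now fix $C\ge1$ with $\delta C/8\ge c_3+2n+3$, and put $\eta:=\om^{-2n-3}$. Then
\begin{equation}\label{dom}
\begin{aligned}
A_j&\le\eta A_{j-1}&&\text{on the first quarter of }J_j,\\
A_{j-1}&\le\eta A_j&&\text{on the last quarter of }J_j.
\end{aligned}
\end{equation}
Define $A$ on $[1,s_0+7\ell]$ as $A_{-1}$ up to $\bar s_0$, as $A_j$ on $[\bar s_j,\bar s_{j+1}]$, and as $A_N$ from $\bar s_N$ on. This function is continuous and decreasing.

\medskip\noindent{\it Gluing.}
For $-1\le j\le N$ let $\chi_j(s)\in[0,1]$ be a smooth function which rises from $0$ to $1$ in the interior of the first quarter of $J_j$, falls to $0$ in the interior of the last quarter of $J_{j+1}$, and is locally constant elsewhere. For $j=-1$ we omit the rise, and for $j=N$ the fall. By \eqref{unif} and \eqref{PN} we can arrange $|\chi_j^{(i)}|\le c(i)\,\om^{2i}$. Put
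$$E:=\sum_{j=-1}^N\chi_jE_j,\qquad\tilde\eps:=\eps^0+\diag(bQ,0),\qquad q:=\curl\curl E-\om^2\tilde\eps E.$$
Each $E_j$ solves \eqref{cc} with $\eps=\tilde\eps$ on the support of $\chi_j$. Hence $q$ is supported in the interior of the quarters in \eqref{dom}. On such a quarter exactly two waves occur. The larger one has amplitude $A$ and cut-off function $1$, and $q$ involves only the smaller one. By Lemma \ref{waves}(i) we have there, for $i\le n$,
\begin{equation}\label{res}
|E|\ge A/4,\qquad|\nabla^iE|\le c\,\om^{2i}A,\qquad|\nabla^iq|\le c\,\om^{2i+4}\eta A.
\end{equation}
On these quarters we define
$$T:=\frac1{\om^2}\Big(\frac{q\otimes E+E\otimes q}{|E|^2}-\frac{(q\cdot E)\,E\otimes E}{|E|^4}\Big),$$
and we put $T:=0$ elsewhere. Then $T$ is smooth, real and symmetric, and $\om^2TE=q$. It is linear in $q$ and homogeneous of degree $-1$ in $E$. So \eqref{res} gives
$$\norm{T}_{C^n}\le c\,\om^{2n+2}\eta=c/\om\le d/2.$$
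Thus $\hat\eps:=\diag(bQ,0)+T$ satisfies $\norm{\hat\eps}_{C^n}\le d$, and $E$ solves \eqref{cc} exactly with $\eps=\eps^0+\hat\eps$.

\medskip\noindent{\it Reflection and truncation.}
With $\Pi:=\diag(1,1,-1)$ we set
$$E(y,-s):=-\Pi E(y,s),\qquad\hat\eps(y,-s):=\Pi\hat\eps(y,s)\Pi.$$
The field \eqref{guided} has this symmetry, and $\curl\curl$ commutes with reflections. So $E$ is a smooth solution of \eqref{cc} for $|s|\le s_0+7\ell$. Let $\zeta(s)$ be a fixed cut-off function which equals $1$ for $|s|\le s_0+5\ell$ and $0$ for $|s|\ge s_0+6\ell$. Put $u:=\zeta\,(E,i\om^{-1}\curl E)$.

Since $g$ is normalized and decays exponentially with rate $\sqrt{m^2-\om^2}$ for $|s|\ge1$, we have $g(1)^2\le2m$ and $\int_{|s|\le s_0}g^2\ge1/2$. Hence $A(1)\le c\,\om^{3/2}$, and the third component of \eqref{guided} shows $\norm{u}\ge1$. By its differential equation, every Sobolev norm of $g$ is bounded by a power of $\om$. By \eqref{comp}, $A_j\le\om^{c_3}A$ on $\supp\chi_j\cap[1,s_0+7\ell]$. Therefore $\norm{u}_{H^1}\le\om^c\le e^\om$.

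Finally, $(M+i\om\Lambda)u=[M,\zeta](E,i\om^{-1}\curl E)$. For $s>0$ in $\supp\zeta'$ we have $E=E_N$ and, by Lemma \ref{waves}(ii), $A_N\le A(1)e^{-K_N\ell/2}$. So
$$\norm{(M+i\om\Lambda)u}_{H^1}\le\om^c\,e^{-P_N\ell/2}.$$
In view of \eqref{PN}, the field $u/\norm{u}$ has the asserted properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
We apply Lemma \ref{layer} successively for $n=1,2,\dots$ with the disjoint intervals $I_n:=[1+4^{-n},1+2\cdot4^{-n}]$ and with
$$d_1:=1/4,\qquad d_{n+1}:=\min\{d_n/2,\,e^{-\om_n^2}\}.$$
In the $n$-th step we first obtain $c_*$. Since $h\to0$, we can then choose the frequency $\om_n\ge n$ so large that
\begin{equation}\label{choice}
e^{-c_*\om_n^2/\log\om_n}+\om_ne^{\om_n-\om_n^2}\le\frac1n\,e^{-h(\om_n)\om_n^2/\log\om_n}.
\end{equation}
Let $\hat\eps_n$ and $u_n$ be the resulting fields, and put
$$\eps:=\eps^0+\sum_n\hat\eps_n,\qquad\mu:=1.$$
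The series converges in every $C^p$, and $\eps\ge1/2$. For $p<n$, $\hat\eps_p$ vanishes on $\supp u_n$. The sum over $p>n$ has $C^1$-norm at most $2e^{-\om_n^2}$. Hence $\norm{(M+i\om_n\Lambda)u_n}_{H^1}$ is bounded by a fixed multiple of the left side of \eqref{choice}.

We embed $\T^2\times(-3,3)$ into $\R^3$ by
$$\Phi(y,s):=\big(\varrho\cos y_1,\ \varrho\sin y_1,\ (4+s)\sin y_2\big),\qquad\varrho:=10+(4+s)\cos y_2.$$
Its Jacobian matrix $J$ has positive determinant. We transport each field $E$ as $J^{-T}E$ and each coefficient $\eps$ as $J\eps J^T/\det J$. Then $\curl E$ and $\eps E$ are both multiplied by $J/\det J$. Hence so are both members of $(M+i\om_n\Lambda)u_n$. By a convex combination we interpolate between the transported coefficients on $\Phi(\{|s|\le2\})$ and the identity outside $\Phi(\{|s|\le5/2\})$. This gives a smooth admissible $\Lambda$ with $r_0=18$.

All norms change by factors which are bounded independently of $n$. Because of the factor $1/n$ in \eqref{choice}, it remains to normalize the $u_n$ and to discard finitely many of them.
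\end{proof}

\begin{rem}
Theorems \ref{upper} and \ref{lower} determine the power of $\om$ but leave a logarithmic gap. The embedding $\Phi$ makes $\mu$ anisotropic, and we do not decide whether $\mu=1$ is possible in $\R^3$.
\end{rem}

\section{Application to the decay of local energy}

\subsection{The solution operator}

Let $\chi_R$ denote multiplication by the indicator function of $B_R$.

\begin{lem}\label{lip}
For $\om\in\R\setminus\{0\}$ and compactly supported $f\in L^2$, the problem $\Max(\Lambda,\om,f)$ has exactly one solution, namely $\cL_\om f:=(\cM-\om-i0)^{-1}f$. If $\om\om'>0$ and $\oh,\oh'\le\varrho$, then
$$\norm{\chi_R\cL_\om\chi_R}\le e^{c\varrho^2\log\varrho},\qquad\norm{\chi_R(\cL_\om-\cL_{\om'})\chi_R}\le e^{c\varrho^2\log\varrho}\,|\om-\om'|.$$
\end{lem}

\begin{proof}
Since $R$ is arbitrary, we may assume $\supp f\subset\overline{B_R}$. Uniqueness follows from Theorem \ref{upper}. By Rellich's lemma, an eigenfunction of $\cM$ with nonzero eigenvalue vanishes outside $B_{r_0}$. It then satisfies the radiation condition and must be zero. So Theorem \ref{lap} applies and defines $\cL_z$ for $\operatorname{Im}z\ge0$, $z\ne0$.

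In the vacuum this operator is
$$\cL^0_zf=(iM+z+z^{-1}\nabla\dv)(G_z*f),\qquad G_z:=e^{izr}/(4\pi r).$$
Let $\zeta\in C_c^\infty(B_{2R})$ equal $1$ on $B_R$. For $\operatorname{Im}z>0$ we have
\begin{equation}\label{rep}
(1-\zeta)\cL_zf=\cL_z^0g_z,\qquad g_z:=-i[M,\zeta]\cL_zf.
\end{equation}
By continuity this persists for $z=\om$. Hence $\cL_\om f$ satisfies the radiation condition, and Theorem \ref{upper} gives the first estimate.

For the second estimate we change the frequency only in the free resolvent, a device used by Vodev \cite{vodev}. Convolution with $G_\om$ and with $\partial_\om G_\om$ maps $L^2(B_{2R})$ to $H^2(B_{2R})$, with norms bounded by a power of $\oh$. Moreover, $iM\cL^0_\om=1+\om\cL^0_\om$. Thus $d:=(\cL^0_\om-\cL^0_{\om'})g_{\om'}$ satisfies
$$\norm{d}_{B_{2R}}+\norm{Md}_{B_{2R}}\le\varrho^{\,c}\,|\om-\om'|\,\norm{\cL_{\om'}f}_{B_{2R}}.$$
By \eqref{rep}, $\cL_{\om'}f+d$ equals $\cL^0_\om g_{\om'}$ outside $\supp\zeta$. So $\cL_{\om'}f+d-\cL_\om f$ solves $\Max(\Lambda,\om,\tilde f)$, where
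$$\tilde f:=(\om'-\om)\cL_{\om'}f+(M_\Lambda-\om)d$$
is supported in $B_{2R}$. Theorem \ref{upper}, applied with $R$ and with $2R$, completes the proof.
\end{proof}

\subsection{The optimal rate}

The solution of the time-dependent Maxwell equations with initial value $v$ is $e^{-it\cM}v$. Let $\mathcal D(t)$ be the supremum of $\norm{e^{-it\cM}v}_{B_R}$ over all $v\in H(\curl)^2$ with
$$\supp v\subset\overline{B_R},\qquad\dv\Lambda v=0,\qquad\norm{v}+\norm{\cM v}\le1.$$

\begin{theo}\label{decay}
\begin{itemize}
\item[\bf(i)] For every admissible $\Lambda$ and all large $t$,
$$\mathcal D(t)\le c\,(\log t)^{-1/2}(\log\log t)^{1/2}.$$
\item[\bf(ii)] There are an admissible $\Lambda\in C^\infty$ and times $t_n\to\infty$ with
$$\mathcal D(t_n)\ge c\,(\log t_n)^{-1/2}(\log\log t_n)^{-1}.$$
\end{itemize}
\end{theo}

\begin{proof}
{\bf(i)} Let $v$ be as above. The Fourier transform of $\Lambda v$ is bounded by $c$, and $|\cdot|^{-1}$ is locally square integrable in $\R^3$. So $w:=iM(-\Delta)^{-1}\Lambda v$ satisfies $\norm{w}_{H^1}\le c$. Since $\dv\Lambda v=0$, we have $v=\cM w$.

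Let $\phi$ be smooth and nonincreasing with $\phi=1$ on $[0,1/2]$ and $\phi=0$ on $[1,\infty)$. Put $\phi_\varrho(\om):=\phi(\oh/\varrho)$ and $\phi_\varrho(0):=0$. Then $0\le1-\phi_\varrho\le2\oh/\varrho$, and the spectral theorem gives
$$\norm{(1-\phi_\varrho(\cM))v}_\Lambda\le\frac2\varrho\big(\norm{\cM v}_\Lambda+\norm{w}_\Lambda\big)\le\frac c\varrho.$$
By Stone's formula,
$$\chi_R\,\phi_\varrho(\cM)e^{-it\cM}\chi_R=\frac1\pi\int e^{-it\om}\phi_\varrho(\om)\operatorname{Im}(\chi_R\cL_\om\chi_R)\,d\om,$$
where the imaginary part refers to the $\Lambda$-scalar product. By Lemma \ref{lip} the matrix elements of $\phi_\varrho\operatorname{Im}(\chi_R\cL_\om\chi_R)$ are Lipschitz functions of $\om$. One integration by parts yields
$$\mathcal D(t)\le c/\varrho+t^{-1}e^{c\varrho^2\log\varrho}.$$
For $\varrho:=c'(\log t/\log\log t)^{1/2}$ with small $c'$, the last term is at most $t^{-1/2}$.

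{\bf(ii)} We apply Theorem \ref{lower} with $h(\om)=1/\log\om$. Put
$$f_n:=(\cM-\om_n)u_n,\qquad\eta_n:=\exp(-\om_n^2/\log^2\om_n),$$
so that $\norm{f_n}_{H^1}\le\eta_n$. The field $v_n:=\cM u_n/\om_n=u_n+f_n/\om_n$ is supported in $B_R$. It satisfies $\dv\Lambda v_n=0$ and $\norm{v_n}+\norm{\cM v_n}\le c\,\om_n$. By Duhamel's formula,
$$\norm{e^{-it\cM}v_n-e^{-it\om_n}u_n}\le c(1+t)\eta_n.$$
For $t_n:=\eta_n^{-1/2}$ the right side tends to zero. Hence $\mathcal D(t_n)\ge c/\om_n$ for large $n$. Since $2\log t_n=\om_n^2/\log^2\om_n$, this is the assertion.
\end{proof}

\appendix

\section{Appendix: the scalar Carleman estimate}

The following estimate is classical; see \cite[Chapter 28]{horm}. We include a proof to make clear that Lipschitz coefficients suffice.

\begin{lem}\label{scalar}
Let $U$ and $\psi$ be as in Lemma \ref{carl}. For every large $\gamma$ and $\varphi=e^{\gamma\psi}$ there are $c,\tau_0>0$ such that
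$$\tau^{1/2}\norm{\nabla p}_\tau+\tau^{3/2}\norm{p}_\tau\le c\norm{\dv\eps\nabla p}_\tau$$
for all $\tau\ge\tau_0$ and all $p\in H^2$ with compact support in $U$.
\end{lem}

\begin{proof}
By density we may assume that $p$ is real and smooth. Put
$$w:=e^{\tau\varphi}p,\quad X:=\eps\nabla\varphi,\quad m:=X\cdot\nabla\varphi,\quad n:=\eps\nabla\psi\cdot\nabla\psi,\quad\vartheta:=2\gamma^2\varphi n.$$
Then $e^{\tau\varphi}\dv\eps\nabla p=P_1w+P_2w+\tau(\vartheta-\dv X)w$, where
$$P_1:=\dv\eps\nabla+\tau^2m,\qquad P_2:=-\tau(2X\cdot\nabla+\vartheta).$$
Integration by parts gives
\begin{align*}
\langle P_1w,P_2w\rangle&=\tau\int\Big(2\sum_{i,j}(\eps\nabla w)_i\,\partial_iX_j\,\partial_jw+(\vartheta-\dv X)\,\eps\nabla w\cdot\nabla w\Big)\\
&\quad+\tau\int\Big(w\,\eps\nabla w\cdot\nabla\vartheta-\big((X\cdot\nabla)\eps\big)\nabla w\cdot\nabla w\Big)\\
&\quad+\tau^3\int\big(\dv(mX)-\vartheta m\big)w^2.
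\end{align*}
The terms quadratic in $\nabla w$ add up to
$$\gamma^2\varphi\big(2(\eps\nabla\psi\cdot\nabla w)^2+n\,\eps\nabla w\cdot\nabla w\big)+O(\gamma\varphi)|\nabla w|^2,$$
and $\dv(mX)-\vartheta m=\gamma^4\varphi^3n^2+O(\gamma^3\varphi^3)$. For fixed large $\gamma$ and all large $\tau$ we obtain
$$\norm{P_1w+P_2w}^2\ge2\langle P_1w,P_2w\rangle\ge c\big(\tau\norm{\nabla w}^2+\tau^3\norm{w}^2\big).$$
The remaining term $\tau(\vartheta-\dv X)w$ is absorbed.
\end{proof}

\section{Appendix: some calculations}

We verify that \eqref{mode} solves \eqref{cc}. Let $B:=bQ$. For a function $e(s)\in\R^2$ put $g:=\kappa^{-2}k\cdot e'$ and $E:=(e\cos(k\cdot y),g\sin(k\cdot y))$. Suppose that
\begin{equation}\label{eode}
e''=\kappa^2e+(k\otimes k-\om^2)Be.
\end{equation}
Then $g'=k\cdot e+k\cdot Be$, so $\dv E=(k\cdot Be)\sin(k\cdot y)$. Up to the trigonometric factors, the tangential and normal parts of $\curl\curl E=\nabla\dv E-\Delta E$ are
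\begin{align*}
(k\cdot Be)k-e''+K^2e&=\om^2(1+B)e,\\
(k\cdot Be)'-g''+K^2g&=-k\cdot e'+K^2g=\om^2g.
\end{align*}
Hence \eqref{eode} implies \eqref{cc} with $\eps=\eps_b$.

In the basis $(\cos\theta,\sin\theta)$, $(-\sin\theta,\cos\theta)$ the matrix $Q(s)$ becomes $Q(\beta)$ with $\beta:=s+2\theta=\sigma+\alpha$, and $k\otimes k-\om^2$ becomes $\diag(\kappa^2,-\om^2)$. If $e$ has the coordinates $(\kappa v_1,\om v_2)$ in this basis, then \eqref{eode} reads
$$v''=\kappa^2v+b\begin{bmatrix}\kappa^2\sin\beta&\kappa\om\cos\beta\\-\kappa\om\cos\beta&\om^2\sin\beta\end{bmatrix}v.$$
We substitute $v=(w_1+w_2,\,w_2-w_1)$ and use
$$\kappa^2+\om^2=K^2,\qquad\kappa^2-\om^2=K^2\cos\alpha,\qquad2\kappa\om=K^2\sin\alpha.$$
The result is
$$w''=\kappa^2w+\frac{bK^2}{2}\begin{bmatrix}\sin\beta&\sin(\beta+\alpha)\\ \sin(\beta-\alpha)&\sin\beta\end{bmatrix}w,$$
which is \eqref{ode}. Finally, $g=K\kappa^{-1}W'$, as in \eqref{mode}.

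\begin{thebibliography}{99}
\bibitem{bella} M. Bellassoued, `Carleman estimates and distribution of resonances for the transparent obstacle and application to the stabilization', {\it Asymptot. Anal.}, 35, (2003), 257--279.
\bibitem{burq} N. Burq, `D\'ecroissance de l'\'energie locale de l'\'equation des ondes pour le probl\`eme ext\'erieur et absence de r\'esonance au voisinage du r\'eel', {\it Acta Math.}, 180, (1998), 1--29.
\bibitem{cms} T. Chaumont-Frelet, A. Moiola, E. A. Spence, `Explicit bounds for the high-frequency time-harmonic Maxwell equations in heterogeneous media', arXiv:2301.07092, (2023).
\bibitem{ck} D. Colton, R. Kress, {\it Inverse Acoustic and Electromagnetic Scattering Theory}, 3rd ed., Springer, New York, (2013).
\bibitem{dem} M. N. Demchenko, `Nonunique continuation for the Maxwell system', {\it J. Math. Sci.}, 185, (2012), 554--566.
\bibitem{ey} M. M. Eller, M. Yamamoto, `A Carleman inequality for the stationary anisotropic Maxwell system', {\it J. Math. Pures Appl.}, 86, (2006), 449--462.
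\bibitem{horm} L. H\"ormander, {\it The Analysis of Linear Partial Differential Operators II, IV}, Springer, Berlin, (1983, 1985).
\bibitem{mesh} V. Z. Meshkov, `On the possible rate of decay at infinity of solutions of second order partial differential equations', {\it Math. USSR Sb.}, 72, (1992), 343--361.
\bibitem{nari} E. E. Narimanov, `Dyakonov waves in biaxial anisotropic crystals', arXiv:1706.08711, (2017).
\bibitem{dlmf} F. W. J. Olver et al. (eds.), {\it NIST Handbook of Mathematical Functions}, Cambridge University Press, Cambridge, (2010).
\bibitem{pauly} D. Pauly, `On the polynomial and exponential decay of eigen-forms of generalized time-harmonic Maxwell problems', arXiv preprint, (2011).
\bibitem{pww} R. Picard, N. Weck, K. J. Witsch, `Time-harmonic Maxwell equations in the exterior of perfectly conducting, irregular obstacles', {\it Analysis}, 21, (2001), 231--263.
\bibitem{plis} A. Pli\'s, `A smooth linear elliptic differential equation without any solution in a sphere', {\it Comm. Pure Appl. Math.}, 14, (1961), 599--617.
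\bibitem{ralston} J. V. Ralston, `Trapped rays in spherically symmetric media and poles of the scattering matrix', {\it Comm. Pure Appl. Math.}, 24, (1971), 571--582.
\bibitem{shapiro} J. Shapiro, `Local energy decay for Lipschitz wavespeeds', {\it Comm. Partial Differential Equations}, 43, (2018), 839--858.
\bibitem{vodev} G. Vodev, `Semi-classical resolvent estimates and regions free of resonances', {\it Math. Nachr.}, 287, (2014), 825--835.
\bibitem{witten} E. Witten, `Supersymmetry and Morse theory', {\it J. Differential Geom.}, 17, (1982), 661--692.
\bibitem{nontrap} `Maxwell's equations in exterior domains: nontrapping resolvent estimates and analysis of PML truncation', arXiv:2612.07811, (2026).
\end{thebibliography}

\end{document}
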